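\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The list size of Reed--Muller codes near the minimum distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a finite field $\F_q$ and a degree $d$, and let $\delta$ be the relative minimum distance of the corresponding Reed--Muller code. The number of codewords in a ball of radius $\delta-\eps$ is bounded independently of the number of variables. This was conjectured by Gopalan, Klivans and Zuckerman, and proved by Bhowmick and Lovett for prime fields and by Bhattacharyya and Bhowmick in general. How the bound depends on $\eps$ has remained open, and polynomial bounds were known only in special cases.

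We prove that the list size is $O_{q,d}(\eps^{-\max\{2,\lceil d/(q-1)\rceil\}})$ for all $q$ and $d$. The exponent is optimal whenever $d\ge q$, and also whenever $q$ is large in terms of $d$. For binary codes of degree $d\ge2$, the list size is therefore $\Theta_d(\eps^{-d})$. We also determine the list size, up to a constant factor, at the minimum distance and slightly beyond it.

The proof adapts the method by which Bhattacharyya and Gopi counted the codewords of locally correctable codes, using the generalized von Neumann inequality and a net for a Gowers norm. We apply it to the list instead of the code. Although the codewords have degree $d$, the list turns out to be governed by the $U^2$ norm, and this lets us count it with Parseval's identity.
\end{abstract}

\section{Introduction}

In \textsf{list decoding}, one is given a received word and asks for all codewords within a prescribed distance of it. The basic combinatorial question is how long this list can be. For codes made of low-degree polynomials, the question goes back to the hard-core predicate of Goldreich and Levin \cite{GL89}, and it underlies applications to learning and hardness amplification \cite{GRS00,STV01}.

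The \textsf{Reed--Muller code} $\RM(n,d)$ consists of the functions $\F_q^n\to\F_q$ of degree at most $d$. We regard $q$ and $d\ge1$ as fixed and let $n$ grow. Write $d=a(q-1)+b$ with $1\le b\le q-1$, and put
\[
\delta=\Big(1-\frac bq\Big)q^{-a},\qquad s=a+1=\Big\lceil\frac d{q-1}\Big\rceil .
\]
For $n\ge s$, the relative minimum distance of the code is $\delta$. Let $L(n,\rho)$ be the largest number of codewords in a Hamming ball of relative radius $\rho$. The codewords of minimum weight show that $L(n,\delta)$ grows exponentially with $n$. Gopalan, Klivans and Zuckerman \cite{GKZ08} conjectured that this growth disappears at every smaller radius, that is,
\[
L(\eps):=\sup_n L(n,\delta-\eps)<\infty\qquad\text{for all }\eps>0 .
\]

The conjecture is now a theorem \cite{BL15,BB15}. Its proofs, however, regularize a system of polynomials to an accuracy that depends on $\eps$, and the resulting bounds are far from polynomial in $1/\eps$. To our knowledge, no polynomial bound was known even for cubics over $\F_3$. Over $\F_2$ a polynomial bound was known, but the correct exponent for general $d$ was not.

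We prove a polynomial bound in all cases and determine the exponent in almost all of them. Throughout, implied constants depend only on $q$ and $d$.

\begin{theorem}[Main Result]\label{thm:main}
Let $q$ be a prime power, $d\ge1$ and $0<\eps<\delta$.
\begin{enumerate}
\item[(i)] $L(\eps)=O(\eps^{-\max\{2,s\}})$ and $L(\eps)=\Omega(\eps^{-s})$. In particular, $L(\eps)=\Theta(\eps^{-s})$ whenever $d\ge q$.
\item[(ii)] If $d<q$ and $\binom qd>q^{d-1}$, then $L(\eps)=\Theta(\eps^{-2})$.
\item[(iii)] There is $c_0=c_0(q,d)>0$ such that $L(n,\rho)=\Theta(q^{sn})$ for all $n\ge s$ and $\delta\le\rho\le\delta+c_0$.
\end{enumerate}
\end{theorem}

For each $d$, only finitely many fields satisfy $d<q$ and $\binom qd\le q^{d-1}$. For these, the theorem places the exponent between $1$ and $2$ but does not determine it.

\subsection{Related Work}

For $d=1$, the bound $O(\eps^{-2})$ is classical \cite{GL89,GRS00}. Gopalan, Klivans and Zuckerman \cite{GKZ08} proved a bound of the form $\eps^{-O(d)}$ for $q=2$, and established their conjecture when $q-1$ divides $d$. Gopalan \cite{Gop13} obtained a polynomial bound for $d=2$ over every field, combining Fourier analysis with the classification of quadratic forms. Our final counting step is in the spirit of his argument.

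Bhowmick and Lovett \cite{BL15} proved the conjecture for prime $q$ using higher-order Fourier analysis. Bhattacharyya and Bhowmick \cite{BB15} extended it to all $q$. We borrow two ideas from \cite{BL15}: replacing the received word by a function of a few polynomials, and a Schwartz--Zippel inequality in which some variables are treated as known (the first assertion of Lemma~\ref{lem:rigid}). We do not use the equidistribution theory of high-rank polynomials, so our argument also gives a new proof of the conjecture.

At radii slightly above $\delta$, the list size was known to be $\exp(\Theta(n))$, for $q=2$ by Kaufman, Lovett and Porat \cite{KLP12} and for prime $q$ by \cite{BL15}. Theorem~\ref{thm:main}(iii) identifies the constant in the exponent. List decoding up to the distance has also been studied for polynomials on the Boolean cube \cite{ABP25}. The recent capacity results for Reed--Solomon codes \cite{BCP26,Jer26} concern a different regime, with one variable and growing degree.

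\subsection{Proof Overview}

Our starting point is an argument of Bhattacharyya and Gopi \cite{BG15}, who bounded the size of affine-invariant locally correctable and locally testable codes. By the generalized von Neumann inequality, a local procedure run on a random affine image of a codeword sees only the part of the codeword that is structured in a Gowers norm. A decomposition theorem supplies a small net for these structured parts. Since codewords are far apart, few of them can share a point of the net.

We run this argument on the list of codewords within distance $\delta+c_0$ of a word $f$. The list is not affine-invariant and comes with no local procedure, so we have to build one. We first approximate $f$ by a function of a few polynomials. We then sample an affine subspace with coordinates $(w,y)$ on which these polynomials do not depend on $y$. On this subspace, a codeword $P$ from the list is close to a function of $w$ alone. This makes $P$ nearly extremal for a Schwartz--Zippel inequality, and we show that it must then depend on $y$ through at most $s$ linear forms. Hence a random $y$-direction $h$ is a period of $P$ on the subspace with probability at least $q^{-s}$. When that happens, $P(z)$ can be read off from $P(z+h)$.

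This behaves like a two-query corrector, which should be controlled by the $U^2$ norm. Our queries are not uniformly distributed, but their distribution has bounded density and is the same for all $P$. A Cauchy--Schwarz step over the list therefore restores uniformity. We conclude that at least half of the list is close to a net whose points are specified by a bounded number of linear forms. A low-degree test then turns this approximate description into an exact one.

None of these steps depends on $\eps$. That parameter enters only at the end, when Parseval's identity counts the possible linear forms.

\paragraph{Organization.} Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:rigid} classifies the nearly extremal polynomials, Section~\ref{sec:structure} proves the structure theorem for lists, and Section~\ref{sec:count} deduces Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

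\subsection{Reed--Muller codes}

Write $\F=\F_q$. Probabilities and expectations over finite sets are uniform unless stated otherwise. Let $\Delta(f,g)=\Pr_x[f(x)\ne g(x)]$ and $\wt(f)=\Delta(f,0)$. The degree of a function on $\F^n$ is the total degree of its \emph{reduced} polynomial, in which each variable has exponent at most $q-1$. Composition with an affine map does not increase the degree. A \emph{flat} is an affine subspace.

\begin{definition}[Minimal words]
Let $e=a'(q-1)+b'$ with $a'\ge0$ and $1\le b'\le q-1$. A \emph{minimal word of degree $e$} is a function
\[
c\prod_{i=1}^{a'}(1-\ell_i^{\,q-1})\prod_{j=1}^{b'}(\ell_{a'+1}-c_j),
\]
where $c\ne0$, the $c_j\in\F$ are distinct, and $\ell_1,\dots,\ell_{a'+1}$ are affine forms with independent linear parts. Its weight is $\delta(e):=(1-b'/q)q^{-a'}$. The minimal words of degree $0$ are the nonzero constants, and $\delta(0):=1$.
\end{definition}

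Thus $\delta=\delta(d)$. The next lemma combines the classification of minimum-weight codewords \cite{DGM70} with a weak form of the known formula for the second weight \cite{BS69,Eri74,Gei08,Bru10}.

\begin{lemma}[Low weights]\label{lem:weights}
For every $q$ and $e$ there is $\gamma>0$ such that the following holds for all $n$. A nonzero function on $\F^n$ of degree at most $e$ either is a minimal word of degree $e$ or has weight at least $\delta(e)+\gamma$.
\end{lemma}

Multiplying minimal words in disjoint variables shows that $\delta(d-e)\delta(e)\ge\delta$ for $0\le e\le d$.

\begin{lemma}[Division]\label{lem:div}
Let $G$ be a minimal word of degree $e$, and let $C\ne0$ vanish wherever $G$ does. Then $C=GC'$ with $\deg C'\le\deg C-e$.
\end{lemma}
\begin{proof}
In suitable affine coordinates, $G$ is a constant times a product of $e$ distinct factors of the form $x_i-t$. The reduced polynomial of $C$ vanishes on each hyperplane $x_i=t$, so it is divisible by each of these factors.
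\end{proof}

We also need the following two known results.

\begin{lemma}[Low-degree test \cite{KR06}]\label{lem:test}
For every $q,d$ and $\rho>0$ there are $k$ and $\rho'>0$ such that the following holds for all $n$ and all $r:\F^n\to\F$. If $\deg(r\circ\psi)\le d$ with probability at least $1-\rho'$ over a random affine map $\psi:\F^k\to\F^n$, then $r$ is within distance $\rho$ of $\RM(n,d)$.
\end{lemma}

\begin{lemma}[Partition into flats \cite{CT15}]\label{lem:flats}
For every $q,d,c,m$ there is $D$ with the following property. Given at most $c$ polynomials of degree at most $d$ on $\F^D$, the space $\F^D$ can be partitioned into $m$-dimensional flats on each of which all the polynomials are constant.
\end{lemma}
Appendix~\ref{app:flats} gives a short proof of Lemma~\ref{lem:flats} in this form.

\subsection{Fourier analysis}

Fix a nontrivial additive character $\chi$ of $\F$. The characters of $\F^n$ are the functions $\chi\circ\xi$, where $\xi$ is a linear form. For $g:\F^n\to\mathbb C$, put
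\[
\|g\|_u=\max_\xi|\E_x\,g(x)\chi(\xi(x))| .
\]
For $|g|\le1$ we have $\|g\|_u\le\|g\|_{U^2}\le\|g\|_u^{1/2}$, so this is the Gowers $U^2$ norm up to a change of exponent. The notation $\|\cdot\|$ without a subscript means the $L^2$ norm for the uniform probability measure.

\begin{lemma}[Von Neumann inequality]\label{lem:vn}
If $|g_2|,|g_3|\le1$, then $|\E_{z,h}\,g_1(z)g_2(z+h)g_3(h)|\le\|g_1\|_u$.
\end{lemma}
\begin{proof}
The expectation is $\sum_\xi\widehat{g_1}(-\xi)\widehat{g_2}(\xi)\widehat{g_3}(-\xi)$. Apply Cauchy--Schwarz and Parseval to the last two factors.
\end{proof}

\begin{lemma}[Counting linear forms]\label{lem:parseval}
Let $\psi:\F^n\times\F^j\to[-1,1]$ satisfy $\E\psi\ge0$, and suppose that $\psi(x,\cdot)=0$ for all $x$ outside a set of measure $\theta$. For each $\eps>0$ there is a set $\Xi$ of at most $q^{2j}\theta/\eps^2$ linear forms on $\F^n$ with the following property. If $\lambda:\F^n\to\F^j$ is linear and $\E_x\psi(x,\lambda(x))\le-\eps$, then $t\cdot\lambda\in\Xi$ for some nonzero $t\in\F^j$.
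\end{lemma}
\begin{proof}
Expand $\psi(x,y)=\sum_t\psi_t(x)\chi(t\cdot y)$, so that $\sum_t\|\psi_t\|^2\le\theta$. Let $\Xi$ be the set of $\xi$ such that $|\E_x\psi_t(x)\chi(\xi(x))|\ge\eps q^{-j}$ for some $t$. Parseval's identity bounds $|\Xi|$. The property follows from
\[
\E_x\psi(x,\lambda(x))=\E\psi+\sum_{t\ne0}\E_x\psi_t(x)\chi(t\cdot\lambda(x)).\qedhere
\]
\end{proof}

\subsection{Two decomposition theorems}

For $f:\F^n\to\F$, let $v_f(x)\in\mathbb R^{\F}$ be the indicator vector of the value $f(x)$. Then $1-\Delta(f,g)=\E_x\ip{v_f(x)}{v_g(x)}$. Given partitions of $\F^n$ or functions on $\F^n$, we write $\E[v_f\mid\cdots]$ for the conditional expectation with respect to the partition they generate. Its values are probability vectors, so its $L^2$ norm is at most $1$.

The first decomposition is for the received word. It is a weak regularity lemma in the style of \cite{FK99}, used for the same purpose in \cite{BL15}.

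\begin{lemma}[Decomposing a word]\label{lem:word}
For every $f:\F^n\to\F$ and $\eta>0$ there is a tuple $\cB$ of at most $\eta^{-2}$ codewords such that $\bar f=\E[v_f\mid\cB]$ satisfies $|\E\ip{v_P}{v_f-\bar f}|\le\eta$ for all $P\in\RM(n,d)$.
\end{lemma}
\begin{proof}
Start with $\cB$ empty. If some $P$ violates the inequality, add it to $\cB$, and let $\bar f'$ be the new conditional expectation. Then $\|\bar f'-\bar f\|\ge|\E\ip{v_P}{\bar f'-\bar f}|>\eta$. By Pythagoras, $\|\bar f\|^2$ increases by more than $\eta^2$, so the process stops in time.
\end{proof}

The second decomposition treats all members of a list at once. They share one partition, and each also gets a few linear forms of its own.

\begin{lemma}[Decomposing a list]\label{lem:list}
Let $\cL\subseteq\RM(n,d)$ be nonempty, let $\tau>0$, and put $J=\lceil\tau^{-2}\rceil$. There are a partition $\cA$ of $\F^n$ into at most $q^{J(J+1)}$ cells and linear maps $\lambda_P:\F^n\to\F^J$, for $P\in\cL$, with the following property. Put
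\[
\bar v_P=\E[v_P\mid\cA,\lambda_P],\qquad u_P=v_P-\bar v_P,\qquad
\nu(P,P')=\max_{\sigma,g}\|u_{P,\sigma}\,g\|_u .
\]
Here $u_{P,\sigma}$ is the coordinate of $u_P$ indexed by $\sigma\in\F$, and $g$ ranges over the functions with $|g|\le1$ that are determined by $(\cA,\lambda_P,\lambda_{P'},P')$. Then $\E_{P,P'\in\cL}\,\nu(P,P')\le\tau$.
\end{lemma}
\begin{proof}
Start with the trivial partition and no linear forms. If the conclusion fails, fix $P'$ with $\E_P\nu(P,P')>\tau$. For each $P$, choose $\sigma,g,\xi$ with $|\E\,u_{P,\sigma}\,g\,(\chi\circ\xi)|=\nu(P,P')$. Refine $\cA$ by the values of $P'$ and of the current $\lambda_{P'}$, and then append to each $\lambda_P$ its form $\xi$.

The function $g\,(\chi\circ\xi)$ is determined by the new $(\cA,\lambda_P)$. So, as in the previous proof, $\|\bar v_P\|^2$ increases by at least $\nu(P,P')^2$. Hence $\E_P\|\bar v_P\|^2$ increases by more than $\tau^2$, and there are at most $J$ steps. Each step multiplies the number of cells by at most $q^{J+1}$. Finally, pad each $\lambda_P$ with zero forms.
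\end{proof}

\section{Nearly Extremal Polynomials}\label{sec:rigid}

For a polynomial $R(x,y)$ in two blocks of variables, define
\[
\omega(R)=\E_x\min_{\sigma\in\F}\Pr_y[R(x,y)\ne\sigma].
\]
This is the distance from $R$ to the nearest function of $x$ alone, of any degree.

\begin{lemma}[Rigidity]\label{lem:rigid}
There is $c_1=c_1(q,d)>0$ such that the following holds. Let $R:\F^n\times\F^m\to\F$ have degree at most $d$ and depend on $y\in\F^m$. Then $\omega(R)\ge\delta$. If $\omega(R)\le\delta+c_1$, then one of the following holds:
\begin{enumerate}
\item[(a)] $R(x,y)=R'(x,\lambda(y))$, where $\lambda$ is a linear form and $\deg R'\le d$;
\item[(b)] $R(x,y)=g(x)+M(x,y)$, where $\deg g\le d$ and $M$ is a minimal word of degree $d$.
\end{enumerate}
In both cases, $R$ is invariant under translating $y$ by a subspace of $\F^m$ of codimension at most $s$.
\end{lemma}

\begin{proof}
Write the reduced polynomial as $R=\sum_\beta C_\beta(x)y^\beta$, so that $\deg C_\beta\le d-|\beta|$. Let $e\ge1$ be the degree of $R$ in $y$, and let $G$ be a nonzero coefficient $C_\beta$ with $|\beta|=e$. Put $R_x=R(x,\cdot)$, and let $X$ be the set of $x$ for which $R_x$ is not constant. Then $X\supseteq\supp G$. For $x\in X$ and $\sigma\in\F$, the polynomial $R_x-\sigma$ is nonzero and has degree at most $e$. Therefore
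\begin{equation}\label{eq:sz}
\omega(R)\ge\Pr[X]\,\delta(e)\ge\wt(G)\,\delta(e)\ge\delta(d-e)\delta(e)\ge\delta .
\end{equation}

Now suppose that $\omega(R)\le\delta+c_1$, with $c_1$ sufficiently small. We will use repeatedly that a polynomial of degree at most $qd$ and weight $O(c_1)$ is zero.

By \eqref{eq:sz}, both $\Pr[X]$ and $\wt(G)$ lie between $\delta(d-e)$ and $\delta(d-e)+O(c_1)$. So $G$ is a minimal word of degree $d-e$, by Lemma~\ref{lem:weights}. For $\beta\ne0$, the polynomial $C_\beta(1-G^{q-1})$ is supported on $X\setminus\supp G$, and hence is zero. Thus $X=\supp G$.

Call $x\in X$ \emph{good} if $R_x=\sigma_x+M_x$ for a constant $\sigma_x$ and a minimal word $M_x$ of degree $e$. By Lemma~\ref{lem:weights} and \eqref{eq:sz}, the points of $X$ that are not good have measure $O(c_1)$. In particular, good points exist.

Write $e=a'(q-1)+b'$ with $1\le b'\le q-1$. Change linear coordinates in $y$ so that, at one good point, the degree-$e$ part of $R_x$ is a multiple of
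\[
y^\alpha=y_1^{q-1}\cdots y_{a'}^{q-1}\,y_{a'+1}^{b'} .
\]
The degree $e$ and the set $X$ do not depend on these coordinates. Every $C_\beta$ with $\beta\ne0$ vanishes outside $X=\supp G$. Lemma~\ref{lem:div} therefore gives
\begin{equation}\label{eq:div}
C_\beta=G\,C'_\beta,\qquad\deg C'_\beta\le e-|\beta|\qquad(\beta\ne0).
\end{equation}
For $|\beta|=e$ the factor $C'_\beta$ is constant. Consequently, the degree-$e$ part of $R_x$ is a nonzero multiple of $y^\alpha$ for \emph{every} $x\in X$.

\emph{Case 1: $e\le q-1$.} For good $x$, the word $M_x$ is a polynomial of degree $e$ in a single linear form. The $e$-th power of that form is proportional to $y_1^e$, so the form is proportional to $y_1$. Hence every $C_\beta$ whose monomial involves another variable has weight $O(c_1)$, and is zero. This gives (a).

\emph{Case 2: $e\ge q$.} Now $\alpha_1=q-1$. For good $x$, the function $y_1M_x$ has degree at most $e$, because $y_1^q=y_1$. It also vanishes wherever $M_x$ does. By Lemma~\ref{lem:div} there is $t(x)\in\F$ with
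\begin{equation}\label{eq:hyper}
(y_1-t(x))(R_x-\sigma_x)=0 .
\end{equation}
Let $\alpha^-$ be obtained from $\alpha$ by lowering the first exponent by one. It is nonzero because $e\ge2$. Comparing coefficients of $y^\alpha$ in \eqref{eq:hyper} gives
\[
t(x)C_\alpha(x)=C_{\alpha^-}(x)+\mathbf 1[q=2]\,C_\alpha(x).
\]
By \eqref{eq:div}, $C_\alpha$ is a nonzero multiple of $G$, and $C_{\alpha^-}$ is $G$ times an affine function. So $t$ agrees on the good points with an affine function, which we also call $t$. Define
\[
M(x,y)=\big(1-(y_1-t(x))^{q-1}\big)\sum_{\sigma\in\F}R(x,\sigma,y_2,\dots,y_m).
\]
The sum kills all monomials whose exponent of $y_1$ is below $q-1$. It therefore has degree at most $d-(q-1)$, and $\deg M\le d$.

For $x\notin X$ we have $M(x,\cdot)=0$. For good $x$, equation \eqref{eq:hyper} says that $M_x$ is supported on the hyperplane $y_1=t(x)$, so $M(x,\cdot)=M_x$. Thus $R-M$ is independent of $y$ for all $x$ outside a set of measure $O(c_1)$. Looking at its coefficients in $y$, we see that it is independent of $y$ for all $x$. Finally, $M$ is nonzero and $\wt(M)\le\omega(R)+O(c_1)$, so $M$ is minimal by Lemma~\ref{lem:weights}. This gives (b).

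The last assertion holds because a minimal word of degree $d$ is a function of $s$ affine forms.
\end{proof}

\section{The Structure of Lists}\label{sec:structure}

Fix $c_0=c_1/4$. The two alternatives in Lemma~\ref{lem:rigid} correspond to two kinds of families of codewords.

\begin{definition}[Pencils and stars]
Let $R\in\RM(n+1,d)$ depend on its last variable. The \emph{pencil} of $R$ is the set of codewords $x\mapsto R(x,\lambda(x))$, where $\lambda$ is a linear form on $\F^n$. The \emph{star} of $g\in\RM(n,d)$ is the set of codewords $g+M$, where $M$ is a minimal word of degree $d$.
\end{definition}

\begin{theorem}[Structure of lists]\label{thm:structure}
Let $f:\F^n\to\F$, and let $\cL$ be a nonempty set of codewords within distance $\delta+c_0$ of $f$. Then some pencil or star contains $\Omega(|\cL|)$ members of $\cL$.
\end{theorem}

We first prove an approximate version, which provides the net.

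\begin{lemma}[A net for the list]\label{lem:net}
For every $\eta>0$ there is $J=J(q,d,\eta)$ such that the following holds for $f$ and $\cL$ as in Theorem~\ref{thm:structure}. There are a partition $\cA$ of $\F^n$ into at most $q^{J(J+1)}$ cells and linear maps $\lambda_P:\F^n\to\F^J$ such that at least half of the $P\in\cL$ are within distance $\eta$ of a function determined by $(\cA,\lambda_P)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:word} with accuracy $c_0$ to obtain $\cB$ and $\bar f$. Choose $T$, and then $m$, so large that
\[
2q^s(1-\delta)^T+2q^{-m}c_0^{-2}+4q^{s+T-m}\le\eta/4 .
\]
Let $D$ be given by Lemma~\ref{lem:flats} for $\lceil c_0^{-2}\rceil q^m$ polynomials and flats of dimension $m$. Put $K=q^{(m+D)(T+2)}$, and choose $\tau>0$ with $2q^{s+1}\sqrt{K\tau}\le\eta/4$. Apply Lemma~\ref{lem:list} with this $\tau$. We will show that
\begin{equation}\label{eq:goal}
\E_{P\in\cL}\|u_P\|^2\le\eta/2 .
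\end{equation}
This suffices. Indeed, at least half of the $P$ then have $\|u_P\|^2\le\eta$. On a cell of $(\cA,\lambda_P)$ where the values of $P$ have distribution $p$, the mean of $|u_P|^2$ is $1-\sum_\sigma p_\sigma^2\ge1-\max_\sigma p_\sigma$. So $P$ is within distance $\|u_P\|^2$ of the function that takes the most frequent value of $P$ on each cell.

\paragraph{The test.} Choose a uniformly random affine map $\phi:\F^m\times\F^D\to\F^n$. Use Lemma~\ref{lem:flats} to partition $\F^D$ into $m$-dimensional flats on which all the polynomials
\[
y\mapsto B(\phi(w,y))\qquad(B\in\cB,\ w\in\F^m)
\]
are constant. Let $Y$ be a uniformly random flat of this partition, and put $V=\F^m\times Y$. On $V$, the function $\bar f\circ\phi$ depends only on $w$.

Given $\phi$ and $Y$, choose independently uniform points $z_0,z_1,\dots,z_T\in V$ and a uniform vector $h_0$ in the direction space of $\{0\}\times Y$. The test outputs
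\[
\zeta=(z,x_1,\dots,x_T,h)=\big(\phi(z_0),\phi(z_1),\dots,\phi(z_T),\ \phi(z_0+h_0)-\phi(z_0)\big).
\]
Its distribution does not depend on $P$. A uniform point of $Y$ is uniform in $\F^D$ and independent of $\phi$. In particular, $z$ is uniform in $\F^n$.

For $P\in\cL$, define a function on $(\F^n)^{T+2}$ by
\[
\Phi_P(\zeta)=\ip{u_P(z)}{v_P(z+h)-\bar v_P(z)}\,\Pi_P(\zeta),\qquad
\Pi_P(\zeta)=\prod_{i=1}^T\mathbf 1[P(x_i+h)=P(x_i)].
\]
Note that $|\Phi_P|\le2$ and $|u_P|^2\le2$. We estimate the mean of $\Phi_P$ under the test in two ways.

\paragraph{Lower bound.} Let $P_V$ be the restriction of $P\circ\phi$ to $V$. By Lemma~\ref{lem:word}, the function $\ip{v_P}{\bar f}$, which takes values in $[0,1]$, has mean at least $1-\delta-2c_0$ on $\F^n$.

For uniform $y\in Y$, the map $w\mapsto\phi(w,y)$ is a uniformly random affine map, so its values are pairwise independent. The average of $\ip{v_P}{\bar f}\circ\phi$ over $\F^m\times\{y\}$ therefore has variance at most $q^{-m}$. By convexity, the same holds for its average over $V$. So, except with probability $q^{-m}c_0^{-2}$, this last average is at least $1-\delta-3c_0$.

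Since $\bar f\circ\phi$ depends only on $w$, the same average is at most $1-\omega(P_V)$. Outside the exceptional event we thus have $\omega(P_V)\le\delta+c_1$. By Lemma~\ref{lem:rigid}, $h_0$ is then a period of $P_V$ with conditional probability at least $q^{-s}$. This is also true, trivially, if $P_V$ does not depend on $y$.

If $h_0$ is a period of $P_V$, then $\Pi_P=1$ and $v_P(z+h)=v_P(z)$, so $\Phi_P=|u_P(z)|^2$. If it is not, then $P_V(\cdot+h_0)-P_V$ is a nonzero polynomial of degree at most $d$, and $\Pi_P=1$ has probability at most $(1-\delta)^T$. Since $z_0$ and $h_0$ are independent given $\phi$ and $Y$, we obtain
\begin{equation}\label{eq:lower}
\E_{\mathrm{test}}\Phi_P\ge q^{-s}\big(\|u_P\|^2-2q^{-m}c_0^{-2}\big)-2(1-\delta)^T .
\end{equation}

\paragraph{Upper bound.} Call the test \emph{degenerate} if $z_0,\dots,z_T,z_0+h_0$ are affinely dependent. This requires that $h_0=0$ or that the $\F^m$-components of $z_0,\dots,z_T$ be affinely dependent. So it has probability at most $2q^{T-m}$.

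There are at most $K$ affinely independent $(T+2)$-tuples in $\F^{m+D}$, and $\phi$ maps each fixed one to a uniformly random tuple. By a union bound, the nondegenerate part of the distribution of $\zeta$ has a density $W\le K$ with respect to the uniform measure on $(\F^n)^{T+2}$. As $\E W\le1$, we have $\|W\|^2\le K$. Since $W$ does not depend on $P$, Cauchy--Schwarz gives
\begin{equation}\label{eq:upper}
\E_P\E_{\mathrm{test}}\Phi_P\le4q^{T-m}+\sqrt K\,\big(\E_{P,P'}\E_\zeta\,\Phi_P(\zeta)\Phi_{P'}(\zeta)\big)^{1/2},
\end{equation}
where $\zeta$ on the right is now uniform.

Averaging $\Pi_P\Pi_{P'}$ over $x_1,\dots,x_T$ leaves a function $\pi(h)\in[0,1]$. Expanding the two inner products then writes $\E_\zeta\Phi_P\Phi_{P'}$ as a signed sum of $4q^2$ terms of the form
\[
\E_{z,h}\,(u_{P,\sigma}\,g)(z)\;g_2(z+h)\;\pi(h).
\]
Here $|g_2|\le1$, and $g$ is a coordinate of $u_{P'}$, possibly multiplied by a coordinate of $\bar v_P$ and a coordinate of $\bar v_{P'}$. So $|g|\le1$, and $g$ is determined by $(\cA,\lambda_P,\lambda_{P'},P')$. By Lemma~\ref{lem:vn}, each term is at most $\nu(P,P')$ in absolute value. The right side of \eqref{eq:upper} is therefore at most $4q^{T-m}+2q\sqrt{K\tau}$. Together with \eqref{eq:lower} and the choice of parameters, this proves \eqref{eq:goal}.
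\end{proof}

It remains to make the approximation exact.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $\rho=\min\{\delta,c_1\}/8$, and take $k$ and $\rho'$ from Lemma~\ref{lem:test}. Put $\eta=\min\{\rho,\rho'/(q^k+1)\}$, take $J$ from Lemma~\ref{lem:net}, and put $\kappa=\min\{\eta^2q^{-J(k+2)},\,q^{-s}/4\}$. All of these depend only on $q$ and $d$.

A \emph{model of rank $j$} for $\cL'\subseteq\cL$ consists of a function $r:\F^n\times\F^j\to\F$ and linear maps $\lambda_P:\F^n\to\F^j$ such that
\[
\Pr_x[P(x)\ne r(x,\lambda_P(x))]\le\eta\qquad\text{for all }P\in\cL' .
\]
There are $O(1)$ functions from $\cA\times\F^J$ to $\F$. So by Lemma~\ref{lem:net} and the pigeonhole principle, a constant fraction of $\cL$ has a model of rank $J$.

Suppose that, for some nonzero $t\in\F^j$ and some linear form $\xi$, more than a $\kappa$ fraction of $\cL'$ satisfies $t\cdot\lambda_P=\xi$. Keep only those $P$. Change basis in $\F^j$ so that $t\cdot y=y_j$, and substitute $y_j=\xi(x)$ in $r$. This gives a model of rank $j-1$. After at most $J$ such steps we have a set $\cL'$ of size $\Omega(|\cL|)$ and a model of rank $j\le J$ with
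\begin{equation}\label{eq:spread}
\Pr_{P\in\cL'}[t\cdot\lambda_P=\xi]\le\kappa\qquad\text{for all }t\ne0\text{ and all }\xi .
\end{equation}

Let $P\in\cL'$ and $x_0,\dots,x_k\in\F^n$ be independent and uniform. We claim that
\begin{equation}\label{eq:tv}
(x_i,\lambda_P(x_i))_{i=0}^k\ \text{ is within total variation distance $\eta$ of uniform.}
\end{equation}
Indeed, for independent $P,P'\in\cL'$, condition \eqref{eq:spread} shows that $\lambda_P-\lambda_{P'}$ is surjective except with probability $q^j\kappa$. Hence the density of the tuple in \eqref{eq:tv} has squared $L^2$ norm
\[
q^{j(k+1)}\Pr[\lambda_P(x_i)=\lambda_{P'}(x_i)\text{ for all }i]\le1+q^{j(k+2)}\kappa\le1+\eta^2 ,
\]
which proves the claim.

Use the tuple in \eqref{eq:tv} as the base point and the $k$ directions of an affine map $\psi:\F^k\to\F^n\times\F^j$. With probability at least $1-q^k\eta$, the function $r\circ\psi$ equals $P$ composed with an affine map, and so has degree at most $d$. For a uniformly random affine map, $\deg(r\circ\psi)\le d$ thus holds with probability at least $1-(q^k+1)\eta\ge1-\rho'$. By Lemma~\ref{lem:test}, $r$ is within distance $\rho$ of some $R\in\RM(n+j,d)$. Using \eqref{eq:tv} again,
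\begin{equation}\label{eq:close}
\Pr_{P,x}[P(x)\ne R(x,\lambda_P(x))]\le2\eta+\rho\le3\rho<\delta/2 .
\end{equation}
Both $P$ and $R(x,\lambda_P(x))$ are codewords, so they are \emph{equal} for at least half of the $P\in\cL'$. Moreover, \eqref{eq:tv} and \eqref{eq:close} give
\[
\omega(R)\le\Pr_{x,y}[R(x,y)\ne f(x)]\le\eta+3\rho+\delta+c_0\le\delta+c_1 .
\]

If $R$ does not depend on $y$, then half of $\cL'$ consists of a single codeword $P_0$, which lies in the pencil of $P_0(x)+y$. Otherwise Lemma~\ref{lem:rigid} applies. In case (a), half of $\cL'$ lies in the pencil of $R'$.

In case (b), half of $\cL'$ satisfies $P(x)=g(x)+M(x,\lambda_P(x))$. The function $M(x,\lambda_P(x))$ is a minimal word unless the linear parts of the $s$ forms defining $M$ become dependent after the substitution. A nontrivial combination of these linear parts has the form $\xi(x)+t\cdot y$ with $(\xi,t)\ne0$. It becomes zero only if $t\ne0$ and $t\cdot\lambda_P=-\xi$. By \eqref{eq:spread}, some combination becomes zero for at most a $q^s\kappa\le1/4$ fraction of $\cL'$. So a quarter of $\cL'$ lies in the star of $g$.
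\end{proof}

\section{The List Size}\label{sec:count}

We use the following description of a minimal word $M$ of degree $d$. Let $\Lambda$ be the $s$-dimensional space spanned by the linear parts of its defining forms. For every basis $\lambda_1,\dots,\lambda_s$ of $\Lambda$, we have $M=N(\lambda_1,\dots,\lambda_s)$ for a minimal word $N$ on $\F^s$. There are $O(1)$ possible $N$, and the support of $N$ has $q-b$ points, where $1\le q-b\le q-1$. In particular, $N$ is not constant along all lines in any one direction. It follows that $M$ determines $\Lambda$.

\begin{theorem}[Upper bound]\label{thm:upper}
$L(\eps)=O(\eps^{-\max\{2,s\}})$ and $L(n,\delta+c_0)=O(q^{sn})$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:structure}, it suffices to count the codewords of a ball that lie in one pencil or one star. A pencil has at most $q^n$ members and a star has $O(q^{sn})$, which gives the second bound. For the first, consider the ball of radius $\delta-\eps$ around $f$.

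For the pencil of $R$, put $\psi(x,y)=\mathbf 1[R(x,y)\ne f(x)]-\delta$. Then $\E\psi\ge\omega(R)-\delta\ge0$ by Lemma~\ref{lem:rigid}. If $R(x,\lambda(x))$ lies in the ball, then $\E_x\psi(x,\lambda(x))\le-\eps$. Lemma~\ref{lem:parseval} leaves $O(\eps^{-2})$ choices for $\lambda$.

For the star of $g$, subtract $g$ from $f$. We must count the minimal words $M$ with $\Delta(M,f)\le\wt(M)-\eps$. Let $S=\supp f$ have measure $\theta$. The condition on $M$ says that
\[
\Pr[x\in S,\ M(x)=f(x)]\ge\Pr[x\in S,\ M(x)=0]+\eps .
\]
Hence $\theta\ge\eps$ and $\Pr[S\cap\supp M]\ge\theta/2$. We choose a basis of the space $\Lambda$ of $M$ one form at a time.

Suppose that independent forms $\lambda_1,\dots,\lambda_i\in\Lambda$ have been chosen, where $0\le i\le s-2$. Extend them to a basis, and write $M=N(\lambda_1,\dots,\lambda_s)$. For $y\in\F^{s-i}$, put
\[
\psi(x,y)=\mathbf 1_S(x)\Big(\tfrac14-\mathbf 1[N(\lambda_1(x),\dots,\lambda_i(x),y)\ne0]\Big).
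\]
For each $x$, the inner indicator has mean at most $(q-1)/q^2\le1/4$ over $y$, so $\E\psi\ge0$. Substituting $y=(\lambda_{i+1}(x),\dots,\lambda_s(x))$ gives mean at most $\theta/4-\theta/2=-\theta/4$. Apply Lemma~\ref{lem:parseval} and take the union over all $N$. We obtain a set of $O(1/\theta)$ forms, depending only on $f$ and $\lambda_1,\dots,\lambda_i$, that contains a form of $\Lambda$ independent of $\lambda_1,\dots,\lambda_i$. Take this form as the new $\lambda_{i+1}$. In this way there are $O(\theta^{-(s-1)})$ choices for $\lambda_1,\dots,\lambda_{s-1}$.

For the last form, fix $N$, put $R(x,y)=N(\lambda_1(x),\dots,\lambda_{s-1}(x),y)$, and let
\[
\psi(x,y)=\mathbf 1[R(x,y)\ne f(x)]-\mathbf 1[R(x,y)\ne0].
\]
This vanishes for $x\notin S$. The polynomial $R$ has weight $\delta$ and depends on $y$, so $\E\psi\ge\omega(R)-\delta\ge0$. Also $\E_x\psi(x,\lambda_s(x))=\Delta(M,f)-\delta\le-\eps$. Lemma~\ref{lem:parseval} leaves $O(\theta/\eps^2)$ choices for $\lambda_s$.

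The number of possible $M$ is therefore $O(\theta^{2-s}\eps^{-2})$. Since $\eps\le\theta\le1$, this is $O(\eps^{-\max\{2,s\}})$.
\end{proof}

The matching examples are of a standard kind; compare \cite{GKZ08,Gop13}.

\begin{theorem}[Lower bound]\label{thm:lower}
$L(\eps)=\Omega(\eps^{-s})$, and $L(n,\delta)=\Omega(q^{sn})$ for $n\ge s$. If $d<q$ and some univariate polynomial of degree $d$ takes two different values $d$ times each, then $L(\eps)=\Omega(\eps^{-2})$.
\end{theorem}

\begin{proof}
Since $L(\eps)\ge1$, we may assume that $\eps$ is small. For $n\ge s$ there are at least $q^{s(n-s)}$ spaces $\Lambda$ of dimension $s$, and each gives a different minimal word $M$ with $M(0)=1$. These words are at distance $\delta$ from $0$, and at distance $\delta-q^{-n}$ from the indicator function of the origin. Taking $n=\lfloor\log_q(1/\eps)\rfloor$ in the second statement gives $L(\eps)=\Omega(\eps^{-s})$.

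Now let $Q$ have degree $d<q$ and take each of the values $\sigma_0\ne\sigma_1$ exactly $d$ times. Choose $f:\F^n\to\{\sigma_0,\sigma_1\}$ uniformly at random. For a nonzero linear form $\lambda$, the number of agreements between $f$ and $Q\circ\lambda$ is binomial with $2dq^{n-1}$ trials and success probability $1/2$. Its mean is $(1-\delta)q^n$. With probability $\Omega(1)$, it exceeds the mean by $\Omega(q^{n/2})$. Non-proportional forms give different codewords. So some $f$ has $\Omega(q^n)$ codewords within distance $\delta-\Omega(q^{-n/2})$. Choosing $n$ with $q^n$ a small constant multiple of $\eps^{-2}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts (i) and (iii) follow from Theorems~\ref{thm:upper} and~\ref{thm:lower}. For (ii), note that there are $\binom qd$ monic polynomials of degree $d$ with $d$ distinct roots in $\F$. If $\binom qd>q^{d-1}$, two of them differ only in the constant term. Either one then satisfies the hypothesis of Theorem~\ref{thm:lower}.
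\end{proof}

\section{Concluding Remarks}

We have shown that the list size of every Reed--Muller code of fixed degree over a fixed field is polynomial in $1/\eps$ at radius $\delta-\eps$, and we have found the exponent whenever $d\ge q$ or $q$ is large in terms of $d$. What remains is the case in which $d<q$ and no univariate polynomial of degree $d$ takes two values $d$ times each. There our bounds are $\Omega(\eps^{-1})$ and $O(\eps^{-2})$. By Theorem~\ref{thm:structure}, closing this gap is a question about a single pencil or star.

The constant factor in our upper bound grows very quickly with $q$ and $d$. It would be interesting to replace it by $q^{\mathrm{poly}(d)}$. One may also ask for an analogue of Theorem~\ref{thm:structure} at the larger radii $\delta(e)$, $e<d$, where polynomials of higher degree should take over the role of linear forms.

\begin{thebibliography}{99}
\bibitem{ABP25} P. Amireddy, A. R. Behera, M. Paraashar, S. Srinivasan and M. Sudan. Low degree local correction over the Boolean cube. In \emph{SODA}, 2025.
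\bibitem{BS69} E. R. Berlekamp and N. J. A. Sloane. Restrictions on weight distribution of Reed--Muller codes. \emph{Information and Control} 14, 1969.
\bibitem{BB15} A. Bhattacharyya and A. Bhowmick. Using higher-order Fourier analysis over general fields. arXiv preprint, 2015.
\bibitem{BG15} A. Bhattacharyya and S. Gopi. Lower bounds for constant query affine-invariant LCCs and LTCs. arXiv preprint, 2015.
\bibitem{BL15} A. Bhowmick and S. Lovett. The list decoding radius of Reed--Muller codes over small fields. In \emph{STOC}, 2015.
\bibitem{BCP26} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005, 2026.
\bibitem{Bru10} A. A. Bruen. Blocking sets and low-weight codewords in the generalized Reed--Muller codes. \emph{Contemporary Mathematics} 523, 2010.
\bibitem{CT15} G. Cohen and A. Tal. Two structural results for low degree polynomials and applications. In \emph{RANDOM}, 2015.
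\bibitem{DGM70} P. Delsarte, J.-M. Goethals and F. J. MacWilliams. On generalized Reed--Muller codes and their relatives. \emph{Information and Control} 16, 1970.
\bibitem{Eri74} D. E. Erickson. \emph{Counting zeros of polynomials over finite fields}. PhD thesis, California Institute of Technology, 1974.
\bibitem{FK99} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.
\bibitem{Gei08} O. Geil. On the second weight of generalized Reed--Muller codes. \emph{Designs, Codes and Cryptography} 48, 2008.
\bibitem{GL89} O. Goldreich and L. A. Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.
\bibitem{GRS00} O. Goldreich, R. Rubinfeld and M. Sudan. Learning polynomials with queries: the highly noisy case. \emph{SIAM Journal on Discrete Mathematics} 13, 2000.
\bibitem{Gop13} P. Gopalan. A Fourier-analytic approach to Reed--Muller decoding. \emph{IEEE Transactions on Information Theory} 59, 2013.
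\bibitem{GKZ08} P. Gopalan, A. R. Klivans and D. Zuckerman. List-decoding Reed--Muller codes over small fields. In \emph{STOC}, 2008.
\bibitem{Jer26} F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870, 2026.
\bibitem{KLP12} T. Kaufman, S. Lovett and E. Porat. Weight distribution and list-decoding size of Reed--Muller codes. \emph{IEEE Transactions on Information Theory} 58, 2012.
\bibitem{KR06} T. Kaufman and D. Ron. Testing polynomials over general fields. \emph{SIAM Journal on Computing} 36, 2006.
\bibitem{STV01} M. Sudan, L. Trevisan and S. Vadhan. Pseudorandom generators without the XOR lemma. \emph{Journal of Computer and System Sciences} 62, 2001.
\end{thebibliography}

\appendix
\section{Proof of the partition lemma (Lemma~\ref{lem:flats})}\label{app:flats}

We use induction on $d$. For $d=0$, take $D=m$. For $d\ge1$, let $D'$ be the dimension that works for degree $d-1$, and let $H_1,\dots,H_c$ be the homogeneous parts of degree $d$ of the given polynomials.

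We claim that, if $D$ is large enough, there are independent vectors $w_1,\dots,w_{D'}\in\F^D$ such that each $H_l(\sum_it_iw_i)$ is the zero formal polynomial in the variables $t_i$. Suppose that $w_1,\dots,w_i$ have been found, and consider
\[
H_l(t_1w_1+\dots+t_iw_i+tw)
\]
for an unknown vector $w$. The coefficients of the monomials not involving $t$ already vanish. The remaining coefficients, at most $c(d+1)^{i+1}$ in total, are homogeneous polynomials in $w$ of degrees between $1$ and $d$. If $D-i>cd(d+1)^{i+1}$, Chevalley's theorem gives a nonzero common zero $w$ in a complement of the span of $w_1,\dots,w_i$. Take it as $w_{i+1}$. This proves the claim.

On each coset of the span of $w_1,\dots,w_{D'}$, all the given polynomials have degree at most $d-1$. Partition each coset using the induction hypothesis. \qed

\end{document}
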